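\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tT}{\widetilde T}
\newcommand{\tg}{\widetilde g}
\numberwithin{equation}{section}

\begin{document}
\title{A power saving for superconcentration in surface growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chatterjee's equivalence between superconcentration and subroughness bounds the variance of several growing surfaces by $Ct/\log t$. This article proves the bound $Ct^{1-c}$, with $c>0$ depending only on the dimension, for surfaces whose heights are maxima or free energies of directed paths. The result covers directed last-passage percolation, directed polymers at every temperature, and a variant of ballistic deposition. It holds in every dimension and for all weights with an exponential moment, and it needs no assumption on the limit shape.
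\end{abstract}
\maketitle

\section{Introduction and results}
Let $f(t,x)$ be the height at time $t$, above the site $x\in\zz^d$, of a random surface with $f(0,\cdot)\equiv0$. If the columns do not interact, then $\var(f(t,x))$ is linear in $t$. Interaction is expected to reduce it to order $t^{2\chi}$ for some $\chi<1/2$.

Chatterjee \cite{C} studied surfaces that evolve by the rule
\begin{equation}\label{rule}
f(t+1,x)=\phi\bigl((f(t,x+a))_{a\in A},z_{t+1,x}\bigr),
\end{equation}
where $A$ consists of the origin and its neighbors, the $z_{t,x}$ are i.i.d.\ standard Gaussian variables, and $\phi$ is monotone in the heights, commutes with adding a constant to them, and is $L_0$-Lipschitz in the noise. Put
\[
\alpha_t=\frac{\var(f(t,0))}{L_0^2t},\qquad \beta_{b,t}=\frac{\ee[(f(t,0)-f(t,b))^2]}{4L_0^2t}.
\]
The main theorem of \cite{C}, in its quantitative form, says that for $b\ne0$,
\begin{equation}\label{old}
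\beta_{b,t}\le\alpha_t\le\frac{C}{|\log\beta_{b,t}|}.
\end{equation}
That paper asks whether the upper bound can be improved. In each of its examples, \eqref{old} gives $\var(f(t,x))\le Ct/\log t$.

The same order was obtained earlier for last-passage percolation \cite{C08,G} and for polymers \cite{AZ}, by the method of Benjamini, Kalai and Schramm \cite{BKS}. To my knowledge it has remained the best bound for these models, outside special cases such as the exactly solvable ones \cite{J,S} and weak disorder. For first-passage percolation, the problem of saving a power was posed by Kesten \cite{K}. A power was recently saved for rotationally invariant continuum models, whose limit shape is a ball, by Basu, Sidoravicius and Sly \cite{BSS} and then by Armstrong and Bou-Rabee \cite{AB}.

This article saves a power for directed lattice models, with no information about the limit shape. The results and the method are described in the rest of this section. Section \ref{examples} treats the examples, and the proofs follow.

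\subsection{Surfaces of path type}
Let $A$ be any finite subset of $\zz^d$, let $\beta\in(0,\infty]$, and let the $z_{t,x}$ be i.i.d.\ real random variables with an arbitrary law. For $a\in A$, let $w_a:\rr\to\rr$ be a nondecreasing function such that $\ee e^{c_0|w_a(z_{1,0})|}<\infty$ for some $c_0>0$. We say that $\phi$ is of \emph{path type} if
\[
\phi(u,z)=\frac1\beta\log\sum_{a\in A}e^{\beta(u_a+w_a(z))}.
\]
For $\beta=\infty$, expressions of this kind are read as maxima. Iterating \eqref{rule} shows that $f(t,x)$ has the same law as
\begin{equation}\label{paths}
H_t=\frac1\beta\log\sum_\gamma\exp\Bigl(\beta\sum_{s=1}^tw_{\gamma_s-\gamma_{s-1}}(z_{s,\gamma_{s-1}})\Bigr),
\end{equation}
where the sum is over paths with $\gamma_0=0$ and steps in $A$. Let $H_t(x)$ be defined in the same way, using only the paths with $\gamma_t=x$.

\subsection{Fluctuation bounds}
If $A$ has one element, then $H_t$ is a sum of i.i.d.\ variables. The main result is that a power is saved in every other case.

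\begin{thm}\label{main}
There is $c>0$, depending only on $d$, with the following property. If $\phi$ is of path type and $|A|\ge2$, then there are constants $\mu$ and $C$ such that for all $t\ge1$ and $x\in\zz^d$,
\[
\var(f(t,x))\le\ee[(f(t,x)-\mu t)^2]\le Ct^{1-c}.
\]
\end{thm}

The proof also handles a fixed endpoint.

\begin{thm}\label{ptp}
In the same setting, let $\mathcal K$ be a compact subset of the relative interior of the convex hull $\conv A$. There is $C$ such that $\var(H_t(x))\le Ct^{1-c}$ whenever $x$ is a sum of $t$ elements of $A$ and $x/t\in\mathcal K$.
\end{thm}

The exponent $c$ produced by the proof is very small. The path structure is used throughout, so the results do not cover every driving function allowed in \cite{C}. In particular, they say nothing about the restricted solid-on-solid example of that paper.

\subsection{The method}
The proof has two parts. The first (Section \ref{layers}) shows that a polymer made of $L$ independent layers beats the Efron--Stein bound by more than any power of $\log L$. If that bound were nearly sharp at some scale, the free energy would be close to a sum of independent Gaussian contributions from blocks of time. We compare it with a translate, at a distance where these contributions are strongly but not perfectly correlated. Strong correlation forces the two polymers to meet. Exchanging their pieces between two meetings then forces perfect correlation, which is a contradiction.

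The second part (Sections \ref{jumps} and \ref{induction}) repeats this gain at all scales with $L$ fixed. To do so, we force the paths through a coarse lattice with only $L^C$ relevant points. The lattice is fitted to the unknown limit shape by John's theorem. Paths are joined to it through short, newly inserted intervals of time.

Improving the Efron--Stein bound scale by scale is the strategy of \cite{BSS}. The idea of inducting on an exponential moment about the limit shape, at a prescribed scale $n^{1/2-\ve}$, is taken from \cite{AB}. In those papers the gain at one scale comes, respectively, from chaos of geodesics and from the averaging argument of \cite{BKS}. Lemma \ref{bk} is a form of the van den Berg--Kesten inequality \cite{BK}; see \cite{GHZ} for other polymer versions. Lemma \ref{cara} is Alexander's convex hull argument \cite{A}, and the fractional moment bounds are of the kind used in \cite{CV}. Orthogonal decompositions are combined with normal approximation, for a different purpose, in \cite{Su}.

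\section{Examples}\label{examples}
\subsection{A variant of ballistic deposition}
The model of \cite[Section 2.2]{C} is
\[
f(t+1,x)=\max\Bigl\{f(t,x)+z_{t+1,x},\ \max_{|b|=1}f(t,x+b)\Bigr\},
\]
with uniform brick heights $z_{t,x}$. It is of path type, with $\beta=\infty$, $w_0(z)=z$, and $w_b=0$ for $|b|=1$. Theorem \ref{main} replaces the bound $Ct/\log t$ by $Ct^{1-c}$. It also allows any law of brick heights with an exponential moment.

\subsection{Last-passage percolation}
Take $d\ge2$, $A=\{e_1,\dots,e_d\}$, $\beta=\infty$ and $w_a(z)=z$, so that the noise variables are the vertex weights. Theorems \ref{main} and \ref{ptp} give variance $O(t^{1-c})$ for the point-to-plane passage time, and for point-to-point passage times in directions interior to the orthant. The weights may be discrete. The Lipschitz functions of Gaussian variables considered in \cite{C} are included.

\subsection{Directed polymers}
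Take $A=\{\pm e_1,\dots,\pm e_d\}$, $\beta<\infty$ and $w_a(z)=z$. The logarithm of the partition function then has variance $O(t^{1-c})$. Its mean is within $O(t^{(1-c)/2})$ of a linear function of $t$, which improves the rate $\sqrt{t/\log t}\,\log\log t$ of \cite{AZ}.

For the last two models, the question about \eqref{old} has the following answer.

\begin{cor}
For the last-passage and polymer surfaces of \cite{C}, there is a constant $C$, depending on the model, such that $\beta_{b,t}\le\alpha_t\le C\beta_{b,t}^{\,c}$ for all $b\ne0$ and $t\ge1$.
\end{cor}
\begin{proof}
We may assume that the weights are not constant. The weights at $(t,0)$ and $(t,b)$ enter $f(t,0)-f(t,b)$ as summands that are independent of the rest. Hence $\beta_{b,t}\ge1/(Ct)$, while $\alpha_t\le Ct^{-c}$ by Theorem \ref{main}. The lower bound is part of \eqref{old}.
\end{proof}

\section{Concentration for layered polymers}\label{layers}
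Fix $\beta\in(0,\infty)$, a nonzero $b\in\zz^d$, and positive integers $m$ and $L$. Group the steps $s=1,\dots,Lm$ into $L$ \emph{layers} of $m$ consecutive steps. Let
\[
0\le K'_s(y,y';z)\le K_s(y,y';z),\qquad y,y'\in\zz^d,
\]
be nondecreasing functions of $z$, with $K_s(y+b,y'+b;z)=K_s(y,y';z)$. They are always evaluated at $z=z_{s,y}$, and we omit this argument. Summing over paths with two fixed endpoints, put
\[
\bar Z=\sum_\gamma\prod_sK_s(\gamma_{s-1},\gamma_s),\qquad Z=\sum_\gamma\prod_sK'_s(\gamma_{s-1},\gamma_s),\qquad F=\frac1\beta\log Z.
\]
Suppose that $0<Z\le\bar Z<\infty$, and that the following hold for some $\ell\ge1/\beta$.
\begin{itemize}
\item[(A1)] There is a set $\mathcal T$, disjoint from $\mathcal T+xb$ for all integers $x\ge L^{35}$, such that $K'_s(y,y')=0$ when $m$ divides $s$ and $y'\notin\mathcal T$. The event $\mathcal B=\{\bar Z>3Z/2\}$ has probability at most $e^{-L}$.
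\item[(A2)] If $m$ divides $s$, then $K_s(y,y'\pm b)\ge e^{-\beta\ell}K_s(y,y')$.
\item[(A3)] Changing the noise in layer $i$ from $\omega_i$ to $\omega_i'$ changes $F$ by at most $U_i(\omega_i)+U_i(\omega'_i)$, where $U_i\ge0$ and $\ee e^{U_i/\ell}\le2$.
\end{itemize}
Assumption (A2) plays the part of subroughness.

\begin{prop}\label{gain}
If $L$ is a power of $4$ that exceeds a universal constant, then
\[
\ee e^{\theta(F-\ee F)}\le2\qquad\text{for}\quad\theta=\frac{(\log L)^{10}}{\ell\sqrt L}.
\]
\end{prop}

We begin with a comparison for pairs of disjoint paths.

\begin{lmm}\label{bk}
Let $Z_1$ and $Z_2$ be countable sums, each of whose terms is a finite product of nonnegative nondecreasing functions of distinct variables from an independent family. Let $Z_{\rm dis}$ be the part of the product $Z_1Z_2$ that comes from pairs of terms with no variable in common. Let $\hat Z_2$ be an independent copy of $Z_2$. Then for every $r>0$,
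\[
\ee\min\{1,Z_{\rm dis}/r\}\le\ee\min\{1,Z_1\hat Z_2/r\}.
\]
\end{lmm}
\begin{proof}
By monotone convergence, we may assume that the sums are finite. Let $\psi(u)=\min\{1,u/r\}$. In the second member of each pair, replace the variables one at a time by independent copies. When $z$ is replaced by $z'$, the sum changes from $h+p(z)+q(z)$ to $h+p(z)+q(z')$. Here $p$ and $q$ are nondecreasing, and $h,p,q$ are determined by the other variables. Since $\psi$ is concave,
\begin{multline*}
\psi(h+p(z)+q(z))+\psi(h+p(z')+q(z'))\\
\le\psi(h+p(z)+q(z'))+\psi(h+p(z')+q(z)).
\end{multline*}
Thus no replacement decreases the expectation. At the end, drop the requirement of disjointness.
\end{proof}

In the rest of this section, all constants are universal. Replacing $F$ by $F/\ell$ and $\beta$ by $\beta\ell$, we assume that $\ell=1$ and $\beta\ge1$. For an interval $I$ of layers, let $\ee_I$ and $\pp_I$ integrate only over the noise in $I$, and put $\Delta_I=F-\ee_IF$. When the layers are revealed in order, the martingale differences are bounded by $U_i+1$. Hence
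\begin{equation}\label{crude}
\ee_Ie^{\lambda\Delta_I}\le e^{C\lambda^2|I|}\quad(|\lambda|\le1/2),\qquad \ee_I\Delta_I^6\le C|I|^3.
\end{equation}
Call $I$ \emph{clean} if $\pp_I(\mathcal B)\le e^{-|I|}$. This is a condition on the noise outside $I$. Let $M$ be a power of $2$ between $(\log L)^2$ and $2(\log L)^2$, and put
\[
\eta=\frac\delta{\log M},\qquad V_k=C_1k^{1-\eta}.
\]

\begin{lmm}\label{var}
There are $\delta,C_1,C_2>0$ such that, for large $L$, every clean dyadic interval $I$ satisfies $\ee_I\Delta_I^2\le V_{|I|}$ and $\ee_I\Delta_I^6\le C_2V_{|I|}^3$.
\end{lmm}

\begin{proof}
We write $o(1)$ for quantities that tend to zero, uniformly in everything else, as $\delta\to0$ and $L\to\infty$. All other constants are chosen before $\delta$ and $L$.

We induct on $k=|I|$. If $k\le M^2$, then $k^{-\eta}\ge e^{-2\delta}\ge1/2$, and the claim follows from \eqref{crude} for large $C_1$ and any $C_2\ge1$. Let $k>M^2$, and freeze the noise outside $I$ at a value for which $I$ is clean. Probabilities now refer to the noise $\omega$ in $I$. By Markov's inequality, a dyadic interval $J\subsetneq I$ fails to be clean with probability at most $e^{-k/2}$. The induction hypothesis and \eqref{crude} therefore give
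\begin{equation}\label{sub}
\ee\Delta_J^2\le(1+o(1))V_{|J|},\qquad \ee(\ee_J\Delta_J^2)^3\le2V_{|J|}^3,\qquad\ee\Delta_J^6\le2C_2V_{|J|}^3.
\end{equation}

\emph{Step 1: the sixth moment.} Rosenthal's inequality for martingale differences $d_j$ \cite[Theorem 21.1]{B} states that
\[
\ee\Bigl(\sum_jd_j\Bigr)^6\le C_0\,\ee\Bigl(\sum_j\ee(d_j^2\mid\mathcal F_{j-1})\Bigr)^3+C_0\sum_j\ee d_j^6.
\]
Reveal $I$ in $h$ equal parts, where $h$ is a fixed power of $2$. Each $d_j$ is a conditional expectation of the corresponding $\Delta_J$, and $V_{k/h}\le2V_k/h$. So \eqref{sub} gives $\ee\Delta_I^6\le16C_0(1+C_2h^{-2})V_k^3$. This is at most $C_2V_k^3$ if $C_2=32C_0$ and $h^2\ge C_2$.

\emph{Step 2: approximate additivity.} Suppose from now on that $\var(F)>V_k$. We will reach a contradiction. Divide $I$ into $M$ equal \emph{blocks}, and each block into $M$ equal \emph{cells}. Change units again so that $V_{k/M}=1$. In the new units $\ell$ and $1/\beta$ are $o(1)$, while $V_k=(1-o(1))M$ and $V_{k/M^2}=(1+o(1))/M$.

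Let $F-\ee F=\sum_SF_S$ be the orthogonal decomposition \cite{ES} over nonempty sets $S$ of cells. Thus $F_S$ depends only on the cells in $S$ and has mean zero in each of them. We have
\[
\sum_S|S|\,\|F_S\|_2^2=\sum_{\text{cells }J}\|\Delta_J\|_2^2\le(1+o(1))M,\qquad\sum_S\|F_S\|_2^2\ge(1-o(1))M.
\]
Subtracting, we get $\sum_{|S|\ge2}|S|\,\|F_S\|_2^2=o(M)$. For a block $B$, put $X_B=\sum_{J\subset B}F_{\{J\}}$. Since $\Delta_B$ is the sum of those $F_S$ for which $S$ meets $B$,
\[
\sum_B\|\Delta_B-X_B\|_2^2=o(M),\qquad\sum_B\|X_B\|_2^2\ge(1-o(1))M.
\]
Also $\|X_B\|_2\le\|\Delta_B\|_2\le1+o(1)$. So there are $M/2$ blocks, not including the first, that satisfy
\begin{equation}\label{good}
\|\Delta_B-X_B\|_2=o(1),\qquad\|X_B\|_2=1+o(1).
\end{equation}
Call these blocks \emph{good}.

For an integer $x$, let $\tau_x$ translate the noise in $I$ by $xb$, so that $(\tau_x\omega)_{s,y}=z_{s,y-xb}$. Put
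\[
D_{B,x}=X_B-X_B\circ\tau_x.
\]
Both $X_B$ and $D_{B,x}$ are sums of $M$ independent centered terms. By \eqref{sub}, these terms have $L^6$ norm $O(M^{-1/2})$. By the Berry--Esseen theorem, the distribution function of $X_B$ is uniformly within $o(1)$ of the standard normal one when $B$ is good. The same holds for $D_{B,x}/\|D_{B,x}\|_2$ when $\|D_{B,x}\|_2$ is bounded below by a positive constant.

\emph{Step 3: correlated polymers meet.} Let $\omega'$ be either $\omega$, or $\omega$ with one block $B_0$ resampled. Given the noise, draw $\gamma$ and $\gamma'$ independently from the Gibbs measures of $Z(\omega)$ and $Z(\tau_x\omega')$. Say that they \emph{meet} at a step $s$ in $I$ if $\gamma'_{s-1}=\gamma_{s-1}+xb$.

We claim that there are an integer $p$ and a number $\kappa>0$ with the following property. Take $p$ good blocks other than $B_0$, each with $\|D_{B,x}\|_2\le\kappa$. Let $\mathcal N$ be the event that the Gibbs probability of meeting in none of them exceeds $1/4$. Then $\pp(\mathcal N)\le1/10$.

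Let $B$ be one of these blocks, and let $e^{\beta Y}$ be the total weight of the pairs of paths that do not meet in $B$. On $\mathcal N$ we have $Y\ge F(\omega)+F(\tau_x\omega')-o(1)$. Let $\hat\omega$ be $\omega'$ with $B$ resampled, and put $\zeta=(\ee_BF)(\omega)+(\ee_BF)(\tau_x\omega')$. By \eqref{good},
\begin{align*}
F(\omega)+F(\tau_x\omega')&=\zeta+2X_B(\omega)+E_1,\\
F(\omega)+F(\tau_x\hat\omega)&=\zeta+X_B(\omega)+X_B(\hat\omega)+E_2,
\end{align*}
where $\|E_i\|_2\le\kappa+o(1)$. In particular $\pp(|E_i|>1/2)\le4\kappa^2+o(1)$. Apply Lemma \ref{bk} conditionally on the noise outside $B$, which determines $\zeta$. Writing $\Psi$ for the standard normal tail, we get for every $a$ that
\begin{align*}
\pp(\mathcal N,\,X_B\ge a)&\le\pp(Y\ge\zeta+2a-1)+4\kappa^2+o(1)\\
&\le\pp\bigl(F(\omega)+F(\tau_x\hat\omega)\ge\zeta+2a-\tfrac32\bigr)+e^{-\beta/2}+4\kappa^2+o(1)\\
&\le\Psi(\sqrt2(a-1))+8\kappa^2+o(1).
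\end{align*}
The events $\{X_B\ge a\}$ are independent. So the average of the left side over the $p$ blocks is at least $\pp(\mathcal N)\Psi(a)-p^{-1/2}-o(1)$. Since $\Psi(\sqrt2(a-1))/\Psi(a)\to0$ as $a\to\infty$, the claim follows by choosing first $a$, and then $p$ and $\kappa$.

\emph{Step 4: the choice of translation.} Let $B$ be a good block, consisting of the steps in $(s_0,s_1]$. Translate the noise in $B$ alone by $b$, and translate $\gamma_s$ by $b$ for $s_0\le s<s_1$. Only the $K$-weights of steps $s_0$ and $s_1$ change. By (A2), $\beta^{-1}\log\bar Z$ changes by at most $2\ell=o(1)$. Since $I$ is clean, $F$ changes by $o(1)$ in probability. By \eqref{good}, $D_{B,1}$ is then $o(1)$ in probability. The normal approximation shows that $\|D_{B,1}\|_2\le\kappa$.

Let $x_B$ be the least $x\in\{1,2,4,\dots\}$ such that $\|D_{B,2x}\|_2>\kappa$ or $x\ge L^{35}$. There are $O(\log L)$ possible values and at least $(\log L)^2/2$ good blocks. Hence some $2p+1$ good blocks have the same value $x$, and all of them satisfy $\|D_{B,x}\|_2\le\kappa$. Let $B_0$ be the middle one. Since $\|D_{B,2x}\|_2\le2\|D_{B,x}\|_2$,
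\begin{equation}\label{alt}
\text{either}\quad x\ge L^{35}\qquad\text{or}\quad\|D_{B_0,x}\|_2>\kappa/2.
\end{equation}

\emph{Step 5: exchanging paths.} By Step 3, with probability at least $4/5$, the paths meet both before and after $B_0$ with Gibbs probability at least $1/2$. For such a pair, exchange the portions between the first and last meetings, translating them by $\mp xb$. This map is injective. It preserves the product of the $K$-weights, provided that the new paths are evaluated in $\omega'$ and $\tau_x\omega$. Therefore, with probability at least $4/5$,
\begin{equation}\label{swap}
\tfrac12Z(\omega)Z(\tau_x\omega')\le\bar Z(\omega')\bar Z(\tau_x\omega).
\end{equation}

Suppose that $x\ge L^{35}$, and take $\omega'=\omega$. Both new paths are outside $\mathcal T$ at the end of $B_0$, so \eqref{swap} holds with $\bar Z-Z$ in place of $\bar Z$. Then $\omega$ or $\tau_x\omega$ belongs to $\mathcal B$. This has probability $o(1)$, a contradiction.

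Otherwise, let $\omega'$ be $\omega$ with $B_0$ resampled. Take logarithms in \eqref{swap}, and use $\pp(\mathcal B)=o(1)$ and \eqref{good}. With probability at least $4/5-o(1)$, we get
\[
D_{B_0,x}(\omega)-D_{B_0,x}(\omega')\le o(1).
\]
The two terms are i.i.d. By \eqref{alt} and the normal approximation, this event has probability $1/2+o(1)$. This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gain}]
Return to the units in which $\ell=1$. Reveal the noise in intervals of $k=\sqrt L$ layers. Let $\mathcal F_j$ be the resulting filtration and $d_j$ the martingale differences of $F$. Let $\mathcal E_j$ be the event that $\pp(\mathcal B\mid\mathcal F_{j-1})\le e^{-L/2}$. On $\mathcal E_j$, the $j$th interval fails to be clean with conditional probability at most $e^{k-L/2}$. Hence $\ee(d_j^2\mid\mathcal F_{j-1})\le2V_k$ on $\mathcal E_j$.

Since $\theta\sqrt k\to0$, the Cauchy--Schwarz inequality and \eqref{crude} give, on $\mathcal E_j$,
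\[
\ee(e^{\theta d_j}\mid\mathcal F_{j-1})\le1+\theta^2\,\ee(d_j^2e^{\theta|d_j|}\mid\mathcal F_{j-1})\le1+C\theta^2\sqrt{kV_k}.
\]
Thus $\ee\exp(\theta\sum_j1_{\mathcal E_j}d_j)\le\exp(C(\log L)^{20}L^{-\eta/4})$. This tends to $1$, because $\eta$ is of order $1/\log\log L$. By Doob's inequality, some $\mathcal E_j$ fails with probability at most $e^{-L/2}$. By Cauchy--Schwarz and \eqref{crude}, that event contributes at most $\exp(C(\log L)^{20}-L/4)$ to $\ee e^{\theta(F-\ee F)}$.
\end{proof}

\section{A model with jumps}\label{jumps}
There is no superconcentration in the direction of an extreme point of $\conv A$, where only one path is available. To obtain bounds that are uniform in the direction, we allow expensive jumps. They will be removed in Section \ref{final}.

Fix a large $t$. In this section and the next, assume that
\begin{equation}\label{standing}
0\in A,\qquad A\text{ generates }\zz^d,\qquad1\le\beta<\infty,\qquad|w_a(z_{s,y})|\le C\log t.
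\end{equation}
No constant will depend on $t$ or $\beta$. Put $\Lambda=t^{0.45}$ and
\begin{equation}\label{kernel}
K_s(y,y')=\sum_{a\in A}\exp\bigl(\beta(w_a(z_{s,y})-\Lambda|y'-y-a|^2)\bigr).
\end{equation}
Let $T_n(x)$ be $\beta^{-1}$ times the logarithm of the total weight of the $n$-step paths from $0$ to $x$.

We will often use McDiarmid's inequality \cite{M}: if a function $X$ of $n$ independent arguments changes by at most $h$ when one argument changes, then $\ee e^{\theta(X-\ee X)}\le e^{\theta^2nh^2/8}$ for all $\theta$. Taking the time slices $(z_{s,y})_y$ as the arguments gives
\begin{equation}\label{mcd}
\ee e^{\theta(T_n(x)-\ee T_n(x))}\le e^{C\theta^2n(\log t)^2}.
\end{equation}

\subsection{The limit shape}
Consider the differentiable concave function
\[
Q(v)=-\Lambda\operatorname{dist}(v,\conv A)^2=-\Lambda|v|^2+\Lambda\max_{a\in\conv A}(2a\cdot v-|a|^2).
\]
The maximum is convex and Lipschitz in $v$, and it differs by $O(1)$ from the maximum over $A$. Hence $\beta^{-1}\log K_s(y,y+x)=Q(x)+O(\Lambda)$, and
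\[
-\Lambda|u|^2\le Q(v+u)-Q(v)-\nabla Q(v)\cdot u\le C\Lambda-\Lambda|u|^2/2.
\]
Apply this to each step with $v=x/n$. Summing over all paths for the upper bound, and using one path with steps $v+O(1)$ for the lower bound, we get $T_n(x)=nQ(x/n)+O(\Lambda n)$.

Let $g_n$ be the least concave function on $\rr^d$ such that $ng_n(x/n)\ge\ee T_n(x)$ for all $x\in\zz^d$. By concatenation of paths, $\ee T_n(x)$ is superadditive in $(n,x)$, so $g_{kn}\ge g_n$. Therefore
\[
g=\sup_ng_n=\lim_{k\to\infty}g_{k!}
\]
is concave. Write $g(n,x)=ng(x/n)$. Each of $g_n$ and $g$ equals $Q+O(\Lambda)$, and so
\begin{equation}\label{trivial}
\ee T_n(x)\le g(n,x),\qquad|T_n(x)-g(n,x)|\le C\Lambda n.
\end{equation}
Let $h$ be $g_n$ or $g$, and let $\lambda$ be a supergradient of $h$ at $v$. Testing on unit vectors gives $|\lambda-\nabla Q(v)|\le C\Lambda$. Consequently,
\begin{equation}\label{tangent}
-C\Lambda(|u|+|u|^2)\le h(v+u)-h(v)-\lambda\cdot u\le\min\{0,\,C\Lambda-\Lambda|u|^2/4\}.
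\end{equation}
(For $|u|<1$, the lower bound follows by concavity from the case $|u|=1$.)

The next lemma substitutes for curvature of $g$.

\begin{lmm}\label{norm}
For every $v\in\rr^d$ and $\rho\in(0,1]$, there are a vector $\lambda_0$ and a Euclidean norm $\|\cdot\|\le C\Lambda|\cdot|$ such that $\varphi(u)=g(v+u)-g(v)-\lambda_0\cdot u$ satisfies
\[
\varphi(u)\le\rho-\|u\|\quad\text{for all }u,\qquad\varphi(u)\ge-d\|u\|\quad\text{if }\|u\|\le\rho/(3d).
\]
\end{lmm}
\begin{proof}
Let $\Sigma$ be the set of all $\lambda$ such that $g(v+u)\le g(v)+\lambda\cdot u+\rho$ for every $u$. This set is compact and convex. By \eqref{tangent}, it contains a neighborhood of a supergradient $p$ of $g$ at $v$. John's theorem \cite{Jo} gives a point $\lambda_0$ and a centered ellipsoid $E$ with $\lambda_0+E\subset\Sigma\subset\lambda_0+dE$. Put $\|u\|=\max_{\lambda\in E}\lambda\cdot u$. The upper bound on $\varphi$ is immediate. Adding it at $u$ and $-u$ for $|u|=1$, and using \eqref{tangent}, gives $\|u\|\le C\Lambda$.

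Now let $\|u\|\le\rho/(3d)$, and let $q$ be a supergradient at $v+u$. Put $h=g(v+u)-g(v)-q\cdot u$. Then $0\le h\le(p-q)\cdot u$, and $g(v+u')\le g(v)+q\cdot u'+h$ for all $u'$. If $h>\rho$, then $p+(\rho/h)(q-p)\in\Sigma$. This would give $\rho\le(\rho/h)(p-q)\cdot u\le2d\|u\|$, which is false. So $h\le\rho$ and $q\in\Sigma$. Hence $\varphi(u)\ge(q-\lambda_0)\cdot u\ge-d\|u\|$.
\end{proof}

\subsection{The error in the mean}
Put $e_0=0$, and for $n\ge1$ define
\[
e_n=\sup_{x\in\zz^d}\bigl(g(n,x)-\ee T_n(x)\bigr),\qquad\delta_n=n\sup_{v\in\rr^d}\bigl(g(v)-g_n(v)\bigr).
\]

\begin{lmm}\label{cara}
For all $N,n\ge1$, we have $e_N\le(N/n)\delta_n+\max_{r\le(d+2)n}e_r$.
\end{lmm}
\begin{proof}
Fix $x\in\zz^d$. By Carath\'eodory's theorem, $Ng_n(x/N)$ is the supremum of $\sum_ia_i\ee T_n(x_i)$ over all representations
\[
(N,x)=\sum_{i=1}^{d+2}a_i(n,x_i),\qquad a_i\ge0,\quad x_i\in\zz^d.
\]
Given such a representation, let $\{a_i\}$ denote the fractional parts. The vector $(r,y)=\sum_i\{a_i\}(n,x_i)$ has integer coordinates, and $r\le(d+2)n$. By concavity, $g(r,y)\ge\sum_i\{a_i\}\ee T_n(x_i)$. Hence
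\[
\ee T_N(x)\ge\sum_i\lfloor a_i\rfloor\ee T_n(x_i)+\ee T_r(y)\ge\sum_ia_i\ee T_n(x_i)-e_r,
\]
where the terms involving $r$ are zero if $r=0$. The lemma follows.
\end{proof}

\begin{lmm}\label{base}
For $n\le t$, we have $e_n\le C\Lambda+C\sqrt n(\log t)^2$.
\end{lmm}
\begin{proof}
Fix $v$ and a supergradient $\lambda$ of $g_n$ at $v$. Put $\theta=1/(\sqrt n\log t)$ and $\Pi=\sum_y\ee e^{\theta(T_n(y)-\lambda\cdot y)}$. Decompose paths at multiples of $n$, and use the subadditivity of $u\mapsto u^{\theta/\beta}$. With Jensen's inequality, this gives
\begin{equation}\label{frac}
\ee T_{kn}(x)\le\theta^{-1}\log\ee e^{\theta T_{kn}(x)}\le\lambda\cdot x+k\theta^{-1}\log\Pi
\end{equation}
for all $k$ and $x$. Thus $ng(v)\le n\lambda\cdot v+\theta^{-1}\log\Pi$. By \eqref{mcd} and the upper bound in \eqref{tangent}, $\Pi\le t^Ce^{\theta n(g_n(v)-\lambda\cdot v)}$. So $\delta_n\le C\sqrt n(\log t)^2$. Now iterate Lemma \ref{cara} with $n=\lfloor N/(2d+4)\rfloor$, and use \eqref{trivial} once $N<2d+4$.
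\end{proof}

We can now state the main estimate for the model with jumps. Put
\[
n_0=t^{0.95},\qquad\sigma_n=(\log t)^3\,n_0^{\ve}\,n^{1/2-\ve}.
\]

\begin{thm}\label{jumpthm}
There is $\ve>0$, depending only on $d$, such that for all large $t$, all $\Lambda^2\le n\le t$ and all $x\in\zz^d$,
\begin{equation}\label{hyp}
\ee\exp\Bigl(\pm\frac{T_n(x)-g(n,x)}{\sigma_n}\Bigr)\le2.
\end{equation}
\end{thm}

\section{Proof of Theorem \ref{jumpthm}}\label{induction}
Let $L$ be a large power of $4$, depending only on $d$, and put $\ve=1/\log L$. We take $t$ large after choosing $L$. In this section $C$ depends only on $d$. The constants in terms written as $O(\Lambda)$ may also depend on $L$ and on the model. Such terms are negligible, because $\Lambda/\sqrt{n_0}\to0$.

For $n\le n_0$, the bound \eqref{hyp} follows from \eqref{mcd} and Lemma \ref{base}. Let $n_0<N\le t$, and assume \eqref{hyp} for $\Lambda^2\le n<N$. By Jensen's inequality, $e_n\le\sigma_n$ for these $n$. The induction step rests on the following lemma.

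\begin{lmm}\label{step}
Let $N/\log L\le n\le N$, and put $\sigma^*=\sigma_N/(\log L)^8$. Then:
\begin{enumerate}
\item[$(1)$] $\ee\exp((T_n(x)-g(n,x))/\sigma^*)\le C$ for every $x\in\zz^d$.
\item[$(2)$] $\delta_{n'}\le C\sigma^*\log L$ for some $n'\in[n,2n]$.
\end{enumerate}
\end{lmm}

\begin{proof}
Define
\[
\tau=\lfloor n/L^{21}\rfloor+1,\qquad m=(L^{20}+2)\tau,\qquad\bar n=L(m-2\tau),\qquad n'=L(m+\tau),
\]
and put $\sigma=\sigma_m$. The induction hypothesis applies at times $\tau$ and $m$. Moreover,
\[
1\le\bar n-n\le L^{21},\qquad n\le n'\le2n,\qquad\sigma_\tau\le\sigma L^{-9},\qquad\sigma\sqrt L\le C\sigma_N.
\]

\emph{Step 1: fixing a direction.} It is enough to prove that for every $v\in\tau^{-1}\zz^d$,
\begin{equation}\label{goal}
\ee\exp\Bigl(\frac{T_{\bar n}(\bar nv)-\bar ng(v)}{\sigma^*}\Bigr)\le C,\qquad n'\bigl(g(v)-g_{n'}(v)\bigr)\le C\sigma^*\log L.
\end{equation}
To deduce (1), choose $v$ within $\sqrt d/\tau$ of $x/n$, and extend each path from $(n,x)$ to $(\bar n,\bar nv)$. By \eqref{trivial} and \eqref{tangent},
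\[
T_n(x)-g(n,x)\le T_{\bar n}(\bar nv)-\bar ng(v)+O(\Lambda).
\]
To deduce (2), write an arbitrary direction as a convex combination of the neighboring points of $\tau^{-1}\zz^d$. Use the concavity of $g_{n'}$, and \eqref{tangent} for $g$. The additional error is again $O(\Lambda)$.

Fix $v\in\tau^{-1}\zz^d$, and apply Lemma \ref{norm} with $\rho=\sigma/(Lm)$. Measure positions at time $s$ relative to $\lfloor sv\rfloor$. In these coordinates, multiply the weight of a step from $y$ to $y'$ by $\exp(-\beta g(v)-\beta\lambda_0\cdot(y'-y))$. The resulting model is invariant in law under spatial translations and under time shifts by $\tau$. For $k$ a multiple of $\tau$, its free energy and limit shape are
\[
\tT_k(\xi)=T_k(kv+\xi)-kg(v)-\lambda_0\cdot\xi,\qquad\tg(k,\xi)=k\varphi(\xi/k).
\]
They satisfy
\begin{equation}\label{decay}
\ee\tT_k(\xi)\le\tg(k,\xi)\le k\rho-\|\xi\|.
\end{equation}

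\emph{Step 2: inserting time.} A \emph{connector} is a passage of duration $\tau$ with a prescribed displacement $\xi$, where $\|\xi\|\le\sigma L^{-22}$. This is smaller than $\tau\rho/(3d)$, so Lemma \ref{norm} and \eqref{hyp} give $\ee\exp(-L^9\tT_\tau(\xi)/\sigma)\le3$.

Suppose that we insert $q$ new time intervals of length $\tau$, with independent noise, into a partition function. Extend each of its terms across these intervals by connectors, in such a way that different terms give disjoint sets of paths. Let $-R$ be the sum of the free energies of the connectors, averaged under the old Gibbs measure. By Jensen's inequality, the new free energy is at least the old one minus $R$. The old Gibbs measure is independent of the new noise, so $\ee e^{L^9R/\sigma}\le3^q$, again by Jensen's inequality. In particular,
\begin{equation}\label{insert}
\ee R\le2q\sigma L^{-9},\qquad\text{and}\qquad\ee e^{R/\sigma}\le2\quad\text{if }q\le2L.
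\end{equation}

\emph{Step 3: the coarse lattice.} Take a basis of $\rr^d$ that is orthogonal for $\|\cdot\|$ and whose vectors have norm $r=\sigma L^{-30}$. Round these vectors to $\zz^d$. This moves them by $O(\Lambda)$ in norm, which is negligible compared with $r$. Let $\Gamma$ be the lattice generated by the rounded vectors, and let $b$ be one of them. Then $\|b\|\le2r$, and distinct points of $\Gamma$ are at least $r/2$ apart. Every $y$ is within $dr$ of a nearest point $\pi(y)\in\Gamma$. Comparing volumes gives
\begin{equation}\label{count}
\sum_{x\in\Gamma}e^{-\|x\|/(\sigma L^4)}\le L^C.
\end{equation}

For $\xi\in\Gamma$, let $F^0(\xi)$ be the free energy of the paths from $0$ to $\xi$ in time $Lm$ that lie in $\Gamma$ at all multiples of $m$. If $x_1,\dots,x_L$ are the displacements of such a path in the $L$ layers, define its \emph{score} to be $S=\sum_i\tg(m,x_i)$. By \eqref{decay},
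\begin{equation}\label{score}
S\le\sigma-\sum_i\|x_i\|.
\end{equation}
Call $\xi$ \emph{accessible} if some such path to $\xi$ has score at least $-\sigma L^2$. The point $0$ is accessible.

\emph{Step 4: applying Proposition \ref{gain}.} Fix an accessible $\xi$. Enlarge the model of Step 3 by allowing, at the end of layer $i$, an extra displacement $k_ib$ with $k_i\in\zz$ and weight $e^{-\beta\sigma|k_i|}$. Let $\bar Z$ be its partition function from $0$ to $\xi$. Let $Z$ be the part of $\bar Z$ in which $|k_i|\le L^4$ for all $i$ and every layer ends in
\[
\mathcal T=\{y\in\Gamma:\|y\|\le\sigma L^4\}.
\]
Put $F=\beta^{-1}\log Z$. If the extra displacements and the constraints are absorbed into the last step of each layer, this is the setting of Section \ref{layers}. We check the assumptions with $\ell=C\sigma\log L$.

Assumption (A2) is clear. For (A3), consider the passages across layer $i$ between points of $\Gamma$ of norm at most $2\sigma L^4$. Let $U_i$ be the largest absolute difference between the free energy of such a passage and the corresponding value of $\tg$. By \eqref{hyp} and \eqref{count}, $\ee e^{U_i/\sigma}\le L^C$. Hence $\ee e^{U_i/\ell}\le2$.

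The separation in (A1) holds because $\|b\|\ge r/2$. By \eqref{score}, the paths with score at least $-\sigma L^2$ are counted in $Z$. So \eqref{hyp} gives
\begin{equation}\label{low}
\ee F\ge-2\sigma L^2,\qquad\pp(F<-2\sigma L^2)\le2^Le^{-L^2}.
\end{equation}
Every term of $\bar Z-Z$ has $\sum_i(\|x_i\|/\sigma+|k_i|)\ge L^4$, where $x_i$ excludes the extra displacement. Summing over these $(x_i,k_i)$, and using \eqref{hyp}, \eqref{score} and \eqref{count}, we get
\begin{equation}\label{out}
\ee(\bar Z-Z)^{1/(\beta\sigma)}\le2^L\sum\exp\Bigl(1-\sum_i\bigl(\|x_i\|/\sigma+|k_i|\bigr)\Bigr)\le L^{CL}e^{-L^4/2}\le e^{-L^4/3}.
\end{equation}
Together with \eqref{low} and Markov's inequality, this proves (A1).

Let $\theta$ be as in Proposition \ref{gain}. For large $L$,
\[
L^{-1/2}\le\theta\sigma\le1,\qquad\theta\sigma^*\ge2,\qquad\theta\le\beta.
\]
Since $e^{\beta F^0(\xi)}\le\bar Z$, we have $e^{\theta F^0(\xi)}\le e^{\theta F}+(\bar Z-Z)^{\theta/\beta}$. The proposition, \eqref{low} and \eqref{out} now give $\ee e^{\theta F^0(\xi)}\le3e^{\theta\ee F}$. Each extra displacement in $Z$ has norm at most $2\sigma L^{-26}$, so it can be replaced by a connector. By \eqref{insert}, $\ee F\le\ee\tT_{n'}(\xi)+\sigma$. We conclude that
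\begin{equation}\label{key}
\ee e^{\theta F^0(\xi)}\le9\exp\bigl(\theta\,\ee\tT_{n'}(\xi)\bigr)\qquad\text{for every accessible }\xi.
\end{equation}

\emph{Step 5: the upper tail.} Cut an unconstrained path into pieces of duration $m-2\tau$, and let $y_0=0,y_1,\dots$ be the endpoints of the pieces. Before the $i$th piece, insert a connector from $\pi(y_{i-1})$ to $y_{i-1}$. After it, insert one from $y_i$ to $\pi(y_i)$. The new path lies in $\Gamma$ at all multiples of $m$. By Step 2, this gives a coupling in which $\tT_{\bar n}(0)\le F^0(0)+R$ and $\ee e^{R/\sigma}\le2$. Also $\ee\tT_{n'}(0)\le\tg(n',0)=0$. By \eqref{key} and Cauchy--Schwarz, $\ee e^{\theta\tT_{\bar n}(0)/2}\le5$. This proves the first bound in \eqref{goal}.

\emph{Step 6: the mean.} Put $D=n'(g(v)-g_{n'}(v))\ge0$. A supergradient of $g_{n'}$ at $v$ gives a vector $\lambda$ such that
\begin{equation}\label{plane}
\ee\tT_{n'}(\xi)\le-D+\lambda\cdot\xi\qquad\text{for all }\xi.
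\end{equation}
Define
\[
\Pi=\sum_{\xi\in\Gamma}\ee\exp\bigl(\theta(F^0(\xi)-\lambda\cdot\xi/2)\bigr).
\]
Apply the insertion of Step 5 to paths of duration $k\bar n$, and then argue as in \eqref{frac}. This gives, for all $k$ and $y$,
\[
\ee\tT_{k\bar n}(y)\le k\sigma+\lambda\cdot\pi(y)/2+k\theta^{-1}\log\Pi.
\]
The difference $\pi(y)-y$ is bounded. Evaluate the least concave majorant of the left side at $0$, divide by $k$, and let $k\to\infty$ along the factorials. The limit is $\tg(\bar n,0)=0$. Therefore $\Pi\ge e^{-\theta\sigma}\ge1/e$.

We now bound $\Pi$ from above. Averaging \eqref{decay} and \eqref{plane} gives
\[
\ee\tT_{n'}(\xi)-\lambda\cdot\xi/2\le-D/2+\sigma-\|\xi\|/2.
\]
By \eqref{key} and \eqref{count}, the accessible points contribute at most $L^Ce^{-\theta D/2}$ to $\Pi$.

Next, consider layer displacements $x_1,\dots,x_L$ whose sum $\xi$ is not accessible. Use $e_m\le\sigma$, superadditivity with $L$ connectors of zero displacement, and \eqref{plane}. They show that
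\[
S\le\ee\tT_{n'}(\xi)+2L\sigma\le\lambda\cdot\xi+2L\sigma.
\]
Combining this with $S<-\sigma L^2$ and \eqref{score}, we get
\[
S-\frac{\lambda\cdot\xi}2\le\frac S2+L\sigma\le-\frac{\sigma L^2}5-\frac14\sum_i\|x_i\|.
\]
By \eqref{hyp}, $\ee e^{\theta F^0(\xi)}\le2^L\sum e^{\theta S}$, where the sum is over layer displacements adding up to $\xi$. So by \eqref{count}, the points that are not accessible contribute at most $L^{CL}e^{-L^{3/2}/5}\le1/10$.

Thus $1/e\le1/10+L^Ce^{-\theta D/2}$, which gives $D\le C\theta^{-1}\log L$. This proves the second bound in \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jumpthm}]
We prove \eqref{hyp} at time $N$. With the plus sign, it follows from part (1) of Lemma \ref{step} and Jensen's inequality, since $\sigma^*/\sigma_N$ is small.

For the minus sign, let $o(1)$ denote quantities that are small when $L$, and then $t$, are large. Take $n'$ from part (2), applied at time $\lceil N/\log L\rceil$. By Lemma \ref{cara}, for every $n\le N$,
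\[
e_n\le C\sigma^*(\log L)^2+\max_{r\le(d+2)n'}e_r=o(1)\sigma_N.
\]
Here we used the induction hypothesis for $r\ge\Lambda^2$ and Lemma \ref{base} for $r<\Lambda^2$. Combined with part (1), this gives
\[
\ee|T_n(x)-g(n,x)|=o(1)\sigma_N\qquad\text{for }N/17\le n\le N.
\]

Write $(N,x)$ as a sum of $16$ integer vectors $(N_i,x_i)$, each within a bounded distance of $(N,x)/16$. By concatenation and \eqref{tangent},
\[
\frac{g(N,x)-T_N(x)}{\sigma_N}\le o(1)+\sum_{i=1}^{16}Y_i,
\]
where the $Y_i$ are independent and $Y_i$ has the law of $(g(N_i,x_i)-T_{N_i}(x_i))/\sigma_N$. Since $\sigma_{N_i}\le\sigma_N/2$, the induction hypothesis gives $\ee e^{2Y_i}\le2$. Hence $\ee e^{Y_i}\le e^a+(2\pp(Y_i>a))^{1/2}$ for every $a>0$. As $\ee|Y_i|=o(1)$, it follows that $\ee e^{Y_i}\le1+o(1)$. This completes the induction.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{ptp}}\label{final}
Fix a large $t$, and consider times $n\le t$. We first arrange that \eqref{standing} holds. Translate $A$ so that it contains $0$, and replace $\zz^d$ by the lattice that $A$ generates. This lattice has rank at least $1$ because $|A|\ge2$. If $\beta<\infty$, rescale the weights so that $\beta=1$. If $\beta=\infty$, replace it by $\beta=t$, which changes $H_n$ and $H_n(x)$ by at most $\log|A|$.

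Next, condition each noise variable on the event $\max_a|w_a(z)|\le C\log t$. If $C$ is large, the old and new variables can be coupled to agree at all relevant sites with probability at least $1-t^{-4}$. Both free energies have $L^4$ norm $O(t\log t)$, so they differ by $O(\log t)$ in $L^2$. We may therefore assume \eqref{standing}.

By \eqref{kernel}, $g\le C\log t$ everywhere and $g\ge-C\log t$ on $\conv A$. Hence the supergradients of $g$ are $O(\log t)$ on compact subsets of the interior of $\conv A$. Put
\[
\mu_t=\max g,\qquad\hat H_n=\frac1\beta\log\sum_xe^{\beta T_n(x)}.
\]
Since $T_n(x)=nQ(x/n)+O(\Lambda n)$, the points with $|x|>Cn$ contribute at most half of this sum. By \eqref{tangent}, $\max_{x\in\zz^d}g(n,x)=n\mu_t+O(\Lambda)$.

We treat the two theorems together. For $t/4\le n\le t$, let $(Y,\hat Y,h)$ denote either
\[
(H_n,\ \hat H_n,\ n\mu_t)\qquad\text{or}\qquad(H_n(x),\ T_n(x),\ g(n,x)),
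\]
where in the second case $x/n$ lies in a fixed compact subset of the interior of $\conv A$. In both cases $Y\le\hat Y$. Theorem \ref{jumpthm} and a union bound give
\begin{equation}\label{hat}
\|\hat Y-h\|_2\le C\sigma_t\log t,\qquad\pp(\hat Y<h-\sqrt t)\le t^{-10}.
\end{equation}
It remains to show that the jumps hardly raise the mean.

\begin{lmm}\label{remove}
If $t/2\le n\le t$, then $\ee Y\ge h-C\sigma_t\log t$.
\end{lmm}
\begin{proof}
At first allow any $n\in[t/4,t]$. Expand the sums in \eqref{kernel}, and group the terms by the sequence $\mathbf k=(k_1,\dots,k_n)$ of jumps $k_s=\gamma_s-\gamma_{s-1}-a_s$. With $j=j(\mathbf k)=\sum_s|k_s|^2$, this gives
\[
e^{\beta\hat Y}=\sum_{\mathbf k}e^{\beta(Y_{\mathbf k}-\Lambda j)}.
\]
Here $Y_{\mathbf k}$ is $H_n$, or $H_n(x-\sum_sk_s)$, computed after translating the noise at each time $s$ by $-(k_1+\dots+k_{s-1})$. Terms with an unreachable endpoint are omitted. There are at most $(2dt+1)^j$ sequences with a given $j$, so
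\begin{equation}\label{max}
\hat Y\le1+\max_{\mathbf k}(Y_{\mathbf k}-\Lambda j/2).
\end{equation}

Let $J=\lceil t^{0.15}\rceil$, and divide time into $J$ intervals of length at most $2t/J$. Suppose first that $1\le j\le J$. Let $\mathbf k'$ be obtained by postponing each jump to the end of its interval. The translations for $\mathbf k$ and $\mathbf k'$ differ at no more than $2jt/J$ times. Given the noise at all other times, $Y_{\mathbf k}-Y_{\mathbf k'}$ has mean zero. Since $\Lambda^2J/t\ge t^{0.05}$, McDiarmid's inequality gives
\[
\pp(Y_{\mathbf k}-\Lambda j/2>Y_{\mathbf k'})\le\exp(-jt^{0.04}).
\]
Now suppose that $j>J$. We have $\ee Y_{\mathbf k}\le h+\sqrt t+Cj\log t$. In the first case this follows from \eqref{hat}. In the second it follows from \eqref{trivial} and the bound on the supergradients of $g$. So McDiarmid's inequality gives
\[
\pp(Y_{\mathbf k}-\Lambda j/2>h-2\sqrt t)\le\exp(-jt^{0.04}).
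\]

Let $W$ be the maximum of $Y_{\mathbf k}$ over the sequences that jump only at the ends of the $J$ intervals, each time by at most $J$ in $\ell^1$ norm. Sum the last two bounds over $\mathbf k$, and use \eqref{hat} and \eqref{max}. This shows that $\hat Y\le W+1$ with probability at least $1-2t^{-10}$. In particular some term of $W$ has a reachable endpoint, so both sides are always $O(t\log t)$. Hence $\ee\hat Y\le\ee W+2$.

We now imitate the jumps in $W$ by ordinary steps. Since $A$ generates the lattice, there is an integer $C_3$ such that every $k$ with $|k|_1\le J$ equals $\sum_{a\ne0}n_aa$ with integers $|n_a|\le C_3J$. Take $C_3J+n_a$ steps equal to $a$ for each $a\ne0$, and add zero steps until there are $2C_3J|A|$ steps in all. The displacement is $k$ plus a vector that does not depend on $k$. Insert this many new times after each of the $J$ intervals, translating the later noise by that vector.

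This adds $q=O(J^2)$ steps and a fixed displacement $y=O(J^2)$. It gives a coupling in which $H_{n+q}$, or $H_{n+q}(x+y)$, is at least $W-Cq\log t$. Neither $q$ nor $y$ depends on $n$ or $x$. Apply the conclusion with $(n-q,x-y)$ in place of $(n,x)$. This changes $h$ by $O(J^2\log t)$, which is less than $\sigma_t$. The lemma now follows from \eqref{hat}.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{ptp}]
Let $t/2\le n\le t$. By Lemma \ref{remove} and \eqref{hat}, the nonnegative variable $\hat Y-Y$ has mean $O(\sigma_t\log t)$. By McDiarmid's inequality, its $L^4$ norm is $O(\sqrt t\log t)$. Recall that $\sigma_t=t^{1/2-\ve/20}(\log t)^3$. H\"older's inequality gives
\[
\|Y-h\|_2\le\|\hat Y-h\|_2+\|\hat Y-Y\|_1^{1/3}\|\hat Y-Y\|_4^{2/3}\le Ct^{(1-c)/2},
\]
where $c=\ve/40$ and $\ve$ is minimized over the dimensions $1,\dots,d$. By the reductions above, this bound also holds in the original model. Taking $Y=H_t(x)$ proves Theorem \ref{ptp}.

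Taking $Y=H_n$ shows that $\var(H_t)\le Ct^{1-c}$, and also that
\[
\Bigl|\frac{\ee H_n}n-\frac{\ee H_t}t\Bigr|\le Ct^{-(1+c)/2}\qquad\text{for }t/2\le n\le t.
\]
Summing over dyadic scales, we see that $\ee H_t/t$ converges to a limit $\mu$, and that $|\ee H_t-\mu t|\le Ct^{(1-c)/2}$. Since $f(t,x)$ has the law of $H_t$, this proves Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997), 30--55.
\bibitem{AZ} K. S. Alexander and N. Zygouras. Subgaussian concentration and rates of convergence in directed polymers. \emph{Electron. J. Probab.} 18 (2013), no.~5.
\bibitem{AB} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124, 2026.
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier. arXiv:2604.01214, 2026.
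\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31 (2003), 1970--1978.
\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985), 556--569.
\bibitem{B} D. L. Burkholder. Distribution function inequalities for martingales. \emph{Ann. Probab.} 1 (1973), 19--42.
\bibitem{C08} S. Chatterjee. Chaos, concentration, and multiple valleys. arXiv:0810.4221, 2008.
\bibitem{C} S. Chatterjee. Superconcentration in surface growth. arXiv:2103.09199, 2021.
\bibitem{CV} F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} 2 (2006), 267--277.
\bibitem{ES} B. Efron and C. Stein. The jackknife estimate of variance. \emph{Ann. Statist.} 9 (1981), 586--596.
\bibitem{GHZ} S. Ganguly, M. Hegde and L. Zhang. van den Berg--Kesten-type correlation inequalities for disjoint polymers in the KPZ universality class. arXiv:2512.17823, 2025.
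\bibitem{G} B. T. Graham. Sublinear variance for directed last-passage percolation. \emph{J. Theoret. Probab.} 25 (2012), 687--702.
\bibitem{J} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000), 437--476.
\bibitem{Jo} F. John. Extremum problems with inequalities as subsidiary conditions. In \emph{Studies and Essays Presented to R. Courant}, Interscience, 1948, 187--204.
\bibitem{K} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993), 296--338.
\bibitem{M} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989, 148--188.
\bibitem{S} T. Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40 (2012), 19--73.
\bibitem{Su} Z.-Y. Su. A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. arXiv:2611.31241, 2026.
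\end{thebibliography}
\end{document}
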